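\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\ep}{\epsilon}

\title{An exactly solvable undirected first-passage percolation model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study shortest paths in the undirected network obtained by drawing, independently in each square of $\ZZ^2$, either two adjacent sides or the two diagonals. We compute the limit shape, which is strictly convex and continuously differentiable. In all but eight directions, the distance has Tracy--Widom fluctuations of order $n^{1/3}$ and converges to the directed landscape, together with its geodesics. The network belongs to a family of solvable undirected models with finite range of dependence, whose limit shapes are dense among all centrally symmetric convex bodies in the plane.
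\end{abstract}

\section{Introduction}

Fix $0<p<1$ and $1<c<2$, and let $B_z$, $z\in\ZZ^2$, be i.i.d.\ Bernoulli($p$) random variables. We draw two edges in the unit square with lower left corner $z$.
\begin{itemize}
\item If $B_z=0$, we draw the bottom side and the right side, each with length $1$.
\item If $B_z=1$, we draw the two diagonals, each with length $c$. They cross without meeting.
\end{itemize}
We call the resulting graph on $\ZZ^2$ the \emph{L--X network}; see Figure~\ref{fig:tiles}. Every edge can be traversed in both directions. Let $T(u,v)$ be the length of a shortest path, or \emph{geodesic}, between $u$ and $v$. Then $T$ is a random metric in the usual sense, and for $c=\sqrt2$ it measures Euclidean length in the network.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.3]
\draw[gray,dotted] (0,0) rectangle (1,1);
\draw[line width=0.6mm] (0,0)--(1,0)--(1,1);
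\node[below] at (0.5,-0.1) {$B_z=0$};
\draw[gray,dotted] (2.5,0) rectangle (3.5,1);
\draw[line width=0.6mm] (2.5,0)--(3.5,1);
\draw[line width=0.6mm] (3.5,0)--(3.07,0.43);
\draw[line width=0.6mm] (2.93,0.57)--(2.5,1);
\node[below] at (3,-0.1) {$B_z=1$};
\end{tikzpicture}
\caption{The two states of a square in the L--X network.}
\label{fig:tiles}
\end{figure}

As in any such model, subadditivity yields a norm $f$, the \emph{limit shape}, with $T(0,\lfloor nv\rfloor)/n\to f(v)$ almost surely. Two basic problems of first-passage percolation, a subject begun by Hammersley and Welsh \cite{HW}, are to compute $f$ in a non-trivial case and to identify the fluctuations of $T$ around it; see \cite{ADH}. In the plane these are expected to be of order $n^{1/3}$, with the directed landscape of \cite{DOV} as their scaling limit.

Some restriction on the dependence between the weights is needed, since H\"aggstr\"om and Meester \cite{HM} realize every symmetric convex shape with stationary ergodic weights. For undirected models with short-range dependence, recent progress has not produced formulas or limit laws. Strict convexity and differentiability of the shape were announced in \cite{OpenAI} for i.i.d.\ exponential weights. The variance is known to be $O(n^{1-\ep})$ for rotationally invariant models \cite{BSS,ABR}.

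Exact results come from directed models, such as geometric last passage percolation \cite{Joh,DV} and the Sepp\"al\"ainen--Johansson model \cite{Sep98}, and from some growth automata \cite{GG}. A few undirected distances reduce to a directed model. The closest to ours are the cross model of Basdevant, Enriquez and Gerin \cite{BEG,BEGG}, and the Bernoulli matching model \cite{Sep97,PS} when it is read as a graph distance. In both, a single family of parallel edges is random, and the shape is curved in one cone of directions (and its opposite) and polygonal elsewhere. To our knowledge, no undirected model with short-range dependence was known to have an explicit strictly convex limit shape, or to converge to the directed landscape in almost every direction.

We show that the L--X network has both properties. With $X=\max(|v_1|,|v_2|)$ and $Y=\min(|v_1|,|v_2|)$, its limit shape is
\begin{equation}\label{eq:LX}
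f(v)=\begin{cases}
cX-(c-1)\sqrt{(1-p)(X^2-Y^2/p)} & \text{if } Y\le pX,\\[2mm]
X+Y-\dfrac{2-c}{1-p}\Bigl(2\sqrt{pXY}-p(X+Y)\Bigr) & \text{if } Y\ge pX.
\end{cases}
\end{equation}
Convergence to the directed landscape holds whenever $Y\ne pX$. Along the axis, for example,
\begin{equation}\label{eq:axis}
\frac{n\bigl(c-(c-1)\sqrt{1-p}\bigr)-T(0,(n,0))}{(c-1)\bigl(\tfrac12\, p\sqrt{1-p}\;n\bigr)^{1/3}}\Rightarrow TW_{GUE}.
\end{equation}

The obstacle to such a result is that a solvable model covers only one cone, and edges introduced to cover a second cone will generally create shortcuts in the first. We get around it with an idea of Ransford \cite{Ran}. He studies a directed model, introduced for exponential weights in \cite{BC}, in which one of the two edges entering each vertex has weight zero. He shows that once the weights on an axis are made non-positive, an entire family of weights drops out of the first-passage value. The cost of changing the boundary is controlled by the point where a geodesic leaves the axis. Each side of a critical line is therefore governed by only one of the two families.

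In the L--X network, any two neighbouring edge directions are coupled in this way. We prove a version of Ransford's identity that handles both neighbours of a given direction at once and allows backtracking. This joins eight solvable models around the origin, along eight critical lines.

The construction relies on the dependence between the edges of a square. It does not settle either problem for i.i.d.\ weights on the nearest-neighbour lattice.

\section{Main results}

Our proofs apply to a larger class of models. Let $e_j$, $j\in\ZZ/2m\ZZ$, be vectors of $\ZZ^2$ going once around the origin counterclockwise, with $e_{j+m}=-e_j$ and $\det(e_j,e_{j+1})=1$. Then $e_{j-1}+e_{j+1}=\kappa_je_j$ for some integers $\kappa_j$, and we assume that $\kappa_j\ge1$. Choose lengths $w_j=w_{j+m}>0$ such that
\[\delta_j:=w_{j-1}+w_{j+1}-\kappa_jw_j>0.\]
Let $\|\cdot\|$ be the function that equals $w_j$ at $e_j$ and is linear on each cone spanned by two consecutive vectors. The condition $\delta_j>0$ makes it convex across the ray through $e_j$, so it is a norm.

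Give each undirected edge $\{z,z+e_j\}$ a state, open or closed, and a weight in $(0,\infty]$, in a way that is stationary and ergodic under translations. Let $T$ be the induced metric. We call the model \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] For each $j$, the edges parallel to $e_j$ are open independently of each other, with probability $q_j\in(0,1)$. The open ones have weight $w_j$, and the closed ones have weight at least $w_j+\delta_j$.
\item[(A2)] For each $j$ there is a sign $\iota\in\{+1,-1\}$ such that, for every vertex $z$, at least one of the edges $\{z,z+\iota e_j\}$ and $\{z,z+\iota e_{j+1}\}$ is open.
\item[(A3)] There is a constant $C$ such that $\PP(T(z,z')>Cr)\le Ce^{-r/C}$ whenever $|z-z'|\le r$.
\end{itemize}
Apart from these conditions, the weights of closed edges are arbitrary. Kingman's theorem, (A3) and the Borel--Cantelli lemma give a limit shape $f$ in the usual way \cite{ADH}, and $f\ge\|\cdot\|$.

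The L--X network is admissible, with missing edges closed and of infinite weight. Here $e_0,\dots,e_3$ are $(1,0),(1,1),(0,1),(-1,1)$, and $(w_j,\kappa_j,q_j)$ is $(1,2,1-p)$ for even $j$ and $(c,1,p)$ for odd $j$. Condition (A2) is visible at the lower left corner of a square for $j=0$, at the upper right corner for $j=1$, and at the lower right corner for $j=2,3$.

To check (A3), suppose that a horizontal edge is missing. From its two ends, follow diagonals up the column of squares until the first square in state $0$, whose bottom side joins the two paths. These detours have geometric tails and are independent for different columns. Vertical edges are treated in the same way, moving left. Chernoff's bound along one horizontal and one vertical segment now gives (A3).

For a fixed $j$, we abbreviate
\[a=e_{j-1},\qquad d=e_j,\qquad b=e_{j+1},\]
write $w_a,w_d,w_b$ for their lengths, and drop the index from $\kappa_j,\delta_j,q_j$. Let $\Cc_j$ be the open cone spanned by $(1-q)a+qd$ and $(1-q)b+qd$. Condition (A2) forces $q_j+q_{j+1}\ge1$, which makes these cones disjoint. When $q_j+q_{j+1}=1$, the cones $\Cc_j$ and $\Cc_{j+1}$ share a boundary ray. For $\xi\in(0,\infty)^2$, put
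\[\gamma(\xi)=\frac{q(\xi_1+\xi_2)+2\sqrt{q\xi_1\xi_2}}{1-q},\qquad
\chi(\xi)=\frac{q^{1/6}\bigl(\sqrt{\xi_1}+\sqrt{q\xi_2}\bigr)^{2/3}\bigl(\sqrt{\xi_2}+\sqrt{q\xi_1}\bigr)^{2/3}}{(1-q)(\xi_1\xi_2)^{1/6}},\]
and let $\gamma_1,\gamma_2$ denote the partial derivatives of $\gamma$.

\begin{theorem}\label{th:shape}
Consider an admissible model. For $v=\alpha a+\beta b\in\Cc_j$, the equation
\begin{equation}\label{eq:rho}
\kappa\rho=\gamma(\alpha-\rho,\beta-\rho)
\end{equation}
has a unique solution $\rho\in(0,\min(\alpha,\beta))$, and
\[f(v)=\alpha w_a+\beta w_b-\delta\rho.\]
Outside the cones $\Cc_j$ we have $f=\|\cdot\|$. The norm $f$ is continuously differentiable away from the origin. Its unit ball is strictly convex if and only if $q_j+q_{j+1}=1$ for all $j$.
\end{theorem}

Squaring turns \eqref{eq:rho} into a quadratic equation. Its solution is
\[\rho=\frac{2\sqrt{q\alpha\beta}-q(\alpha+\beta)}{1-q}\quad\text{if }\kappa=1,\qquad
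\rho=\frac12\sqrt{\frac{q\bigl(4\alpha\beta-q(\alpha+\beta)^2\bigr)}{1-q}}\quad\text{if }\kappa=2,\]
which gives \eqref{eq:LX}.

There is also a planar example. In the triangular lattice with unit lengths, delete one uniformly chosen edge from each upward triangle, independently. The graph distance is admissible with $m=3$, $\kappa_j=1$ and $q_j=2/3$. Its limit shape is a hexagon with corners rounded off by conic arcs.

To describe the fluctuations, let $\Lc$ be the directed landscape, a random continuous function on $\RR^4_\uparrow=\{(x,s;y,t):s<t\}$. We say that random functions \emph{converge to $\Lc$} if they can be coupled with $\Lc$ so that the convergence is uniform on compact sets, in probability.

\begin{theorem}\label{th:fluct}
Consider an admissible model and a vector $v=\alpha a+\beta b\in\Cc_j$. Let $g$ be the differential of $f$ at $v$, and define
\[\xi=(\alpha-\rho,\beta-\rho),\qquad \sigma=\frac{\delta\,\chi(\xi)}{\kappa+\gamma_1(\xi)+\gamma_2(\xi)}.\]
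There is a non-zero multiple $\zeta$ of $a-b$ such that, with $z_n(x,t)=\lfloor ntv+n^{2/3}x\zeta\rfloor$, the functions
\begin{equation}\label{eq:Tn}
T_n(P;Q)=\frac{g\bigl(z_n(Q)-z_n(P)\bigr)-T\bigl(z_n(P),z_n(Q)\bigr)}{\sigma n^{1/3}}
\end{equation}
converge to $\Lc$. In particular,
\[\frac{nf(v)-T(0,\lfloor nv\rfloor)}{\sigma n^{1/3}}\Rightarrow TW_{GUE}.\]
\end{theorem}

For the L--X network and $v=(1,0)$, this is \eqref{eq:axis}. The theorem cannot be extended to the remaining directions. There $f(v)=\|v\|$, so $T(0,\lfloor nv\rfloor)-nf(v)$ is bounded below by a constant. See \cite{RVV} for the behaviour of the Sepp\"al\"ainen--Johansson model along its critical line.

\begin{corollary}\label{co:geo}
In the setting of Theorem~\ref{th:fluct}, let $\pi_n$ be any geodesic from $0$ to $\lfloor nv\rfloor$. The set of $(x,t)$ for which $ntv+n^{2/3}x\zeta$ is a vertex of $\pi_n$ converges in law, in the Hausdorff distance, to the graph of the landscape geodesic from $(0,0)$ to $(0,1)$.
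\end{corollary}

\begin{corollary}\label{co:dense}
For every norm $N$ on $\RR^2$ and every $\ep>0$, there is an admissible model with bounded weights and finite range of dependence such that $(1-\ep)N\le f\le(1+\ep)N$, the unit ball of $f$ is strictly convex, and Theorem~\ref{th:fluct} applies in all but finitely many directions.
\end{corollary}

The proofs use two known theorems. Place i.i.d.\ weights on $\ZZ^2$ that equal $k\ge0$ with probability $(1-q)q^k$. Let $G(u;u')$ be the largest weight of an up-right path from $u$ to $u'$, endpoints included. Recall from \cite{Joh} that $G(0;u_n)/n\to\gamma(\xi)$ in probability whenever $u_n/n\to\xi$.

\begin{theorem}[{Dauvergne and Vir\'ag \cite[Theorem 1.7]{DV}}]\label{th:DV}
For each $\xi\in(0,\infty)^2$ there is a vector $\theta$, not parallel to $\xi$, such that, with $u_n(x,t)=\lfloor nt\xi+n^{2/3}x\theta\rfloor$, the functions
\[\frac{G\bigl(u_n(P);u_n(Q)\bigr)-\nabla\gamma(\xi)\cdot\bigl(u_n(Q)-u_n(P)\bigr)}{\chi(\xi)n^{1/3}}\]
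converge to $\Lc$.
\end{theorem}

\begin{theorem}[{Dauvergne and Zhang \cite[Theorem 1.1]{DZ}}]\label{th:DZ}
Let $\Mc$ be a random real function on $\QQ^4\cap\RR^4_\uparrow$ with the following properties.
\begin{itemize}
\item[(i)] $\Mc(O;P)+\Mc(P;Q)\le\Mc(O;Q)$ whenever the three points have increasing times.
\item[(ii)] For rational $s_1<\dots<s_k$, the functions $\Mc(\cdot,s_i;\cdot,s_{i+1})$ are independent.
\item[(iii)] For each $P\in\QQ^2$, the function $\Mc(P;\cdot)$ has the same law as $\Lc(P;\cdot)$.
\end{itemize}
Then $\Mc$ extends to a directed landscape.
\end{theorem}

We also need some basic properties of $\Lc$ from \cite{DOV}. It is stationary, and $\Lc(0,0;0,1)$ has law $TW_{GUE}$. Almost surely, geodesics exist between all pairs of points in $\RR^4_\uparrow$, and the geodesic between a fixed pair is unique. Finally, by \cite[Corollary 10.7]{DOV}, on each bounded subset of $\RR^4_\uparrow$ we have
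\begin{equation}\label{eq:Lbound}
\Bigl|\Lc(x,s;y,t)+\frac{(x-y)^2}{t-s}\Bigr|\le Z\,(t-s)^{1/4}
\end{equation}
for a random variable $Z$ with finite moments of all orders.

\section{Proof of Theorem \ref{th:shape}}

The index $j$ is fixed in this section and the next. Constants $C$ depend only on the model and may change from line to line.

We compare $T$ with an auxiliary model that sees only the edges parallel to $d$. Its paths take steps $a$, $b$, $d$ and $-d$, at costs
\[w(a)=w_a,\qquad w(b)=w_b,\qquad w(d)=w_d,\qquad w(-d)=-w_d.\]
A step $d$ must follow an open edge. The steps $a$, $b$ and $-d$ are always allowed, and we call them \emph{unrestricted}. Let $H(u,v)$ be the least cost of such a path from $u$ to $v$.

For $V\in\RR^3$, set
\[\Pi(V)=V_1a+V_2b+V_3d,\qquad W(V)=V_1w_a+V_2w_b+V_3w_d.\]
The \emph{type} of a path is the vector $V\in\ZZ^3$ in which $V_1$ and $V_2$ count the steps $a$ and $b$, and $V_3$ is the number of steps $d$ minus the number of steps $-d$. A path of type $V$ has displacement $\Pi(V)$ and cost $W(V)$.

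Since $\det(a,d)=1$ and $\det(b,d)=-1$, the kernel of $\Pi$ in $\ZZ^3$ is generated by $k=(1,1,-\kappa)$. We have $W(k)=\delta>0$, and types satisfy $V_1\ge0$. Hence the minimum defining $H(u,v)$ is attained, and all optimal paths have the same type. The function $H$ satisfies the triangle inequality. The unrestricted steps generate $\ZZ^2$ as a semigroup, so moving an endpoint by a bounded amount changes $H$ by a bounded amount.

If a path contains both $d$ and $-d$, then two such opposite steps are separated only by steps $a$ and $b$. Deleting this pair translates the unrestricted steps between them and leaves the rest of the path in place. Thus
\begin{equation}\label{eq:cancel}
\text{some optimal path does not contain both $d$ and $-d$.}
\end{equation}

The next lemma is deterministic, and is our counterpart of \cite[Lemma 3.1]{Ran}. It says that an optimal path for $H$ can be found in the original model, except for the parts before its first step $d$ and after its last. Condition \eqref{eq:exit} bounds these two exit segments.

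\begin{lemma}\label{le:compare}
We have $H(u,v)\le T(u,v)$ for all $u,v$. Suppose that $r\ge1$ is an integer such that, for each unrestricted step $e$,
\begin{equation}\label{eq:exit}
H(u,v)<H(u,v-re)+rw(e)\qquad\text{and}\qquad H(u,v)<rw(e)+H(u+re,v).
\end{equation}
Then there are vertices $u',v'$ with $|u-u'|\le Cr$, $|v-v'|\le Cr$ and $T(u',v')\le H(u,v)+Cr$.
\end{lemma}

\begin{proof}
For the first claim, it suffices to show that $H(z,z+e_i)$ is at most the weight of the edge $\{z,z+e_i\}$, for all $z$ and $i$. Suppose that $e_i=d$. If the edge is open there is nothing to prove. If it is closed, take a step $a$, a step $b$ and $\kappa-1$ steps $-d$, at total cost $w_d+\delta$.

Every other $e_i$ lies in the cone spanned by $b$ and $-d$, or in the cone spanned by $a$ and $-d$. The two cases are alike, so consider the first. As $b$ and $-d$ form a basis of $\ZZ^2$, we have $e_i=lb-l'd$ with integers $l,l'\ge0$. Therefore
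\[H(z,z+e_i)\le lw_b-l'w_d=\|lb\|-\|l'd\|\le\|e_i\|=w_i.\]

Now assume \eqref{eq:exit}. A block of consecutive unrestricted steps can be permuted without affecting the rest of a path. So if an optimal path begins or ends with such a block, each of $a,b,-d$ occurs in it fewer than $r$ times. Take an optimal path as in \eqref{eq:cancel}. If it has no step $d$, then it has fewer than $3r$ steps, and we can take $u'=v'=u$. We may therefore assume that it contains $d$ and does not contain $-d$.

By (A2), each $e\in\{a,b\}$ has one of the following two properties, and we assign it one such label.
\begin{itemize}
\item \emph{Outgoing:} for every $z$, one of $\{z,z+e\}$ and $\{z,z+d\}$ is open.
\item \emph{Incoming:} for every $z$, one of $\{z-e,z\}$ and $\{z-d,z\}$ is open.
\end{itemize}
Order the three letters $a,b,d$ so that the incoming ones come before $d$ and the outgoing ones come after $d$. Among the finitely many optimal paths without $-d$, choose the one whose sequence of steps is lexicographically first. We claim that it uses only open edges between its first and last steps $d$.

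Suppose that a step $e\in\{a,b\}$ in this part of the path follows a closed edge. If $e$ is outgoing, look ahead to the next $d$. The path contains a block $e\,\omega\,d$, where $\omega$ is a word in $a$ and $b$. The edge in direction $d$ leaving the start of this block is open, so the block can be replaced by $d\,\omega\,e$.

If $e$ is incoming, look back to the previous $d$. The path contains a block $d\,\omega\,e$, and the edge in direction $d$ entering the end of this block is open. The block can then be replaced by $e\,\omega\,d$.

Either replacement keeps the endpoints and the cost, and gives a lexicographically earlier path. This proves the claim. Let $u'$ be the start of the first step $d$ and $v'$ the end of the last one. Then $T(u',v')\le H(u,v)$, and the initial and final blocks have fewer than $2r$ steps each.
\end{proof}

Suppose that $r=r_n$ grows at least like a power of $n$. By (A3) and a union bound, with probability tending to one, $T(z,z')\le Cr$ for all the pairs $(u,u')$ and $(v,v')$ that can occur in the lemma with $|u|,|v|\le n^2$. On this event,
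\begin{equation}\label{eq:sandwich}
0\le T(u,v)-H(u,v)\le Cr\qquad\text{whenever $|u|,|v|\le n^2$ and \eqref{eq:exit} holds.}
\end{equation}

We next solve the auxiliary model. The argument follows the furthest point reached on each line, as in Ukkonen's algorithm for edit distance \cite{Ukk}. For $\kappa=1$ and $\kappa=2$ it is the known passage to the corner growth model or to discrete-time TASEP; compare \cite{PS,BEG}.

\begin{lemma}\label{le:LPP}
The random set $\Rc=\{V\in\ZZ^3:H(0,\Pi V)\le W(V)\}$ has the same law as
\[\Rc^G=\{V\in\ZZ^3:\ V_1,V_2\ge0,\ G(0;(V_1,V_2))\ge V_3\}.\]
\end{lemma}

\begin{proof}
A loop of type $k$ made of unrestricted steps can be appended to any path. Hence $\Rc$ is the set of types of paths starting at $0$. For $i,i'\ge0$, let $F(i,i')$ be the largest $l$ with $(i,i',l)\in\Rc$. All smaller values of $l$ also occur, because $-d$ is unrestricted. Put $S(0,0)=0$, and otherwise
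\[S(i,i')=\max\bigl(F(i-1,i'),F(i,i'-1)\bigr),\]
where $F=-\infty$ outside the quadrant. After its last step $a$ or $b$, a path can advance in direction $d$ only until it meets a closed edge. So $F(i,i')=S(i,i')+R(i,i')$, where $R(i,i')$ is the number of consecutive open edges in direction $d$ starting from $\Pi(i,i',S(i,i'))$.

Reveal the variables $R(i,i')$ in order of increasing $i+i'$. The only earlier indices that involve the same line of edges as $(i,i')$ are $(i-h,i'-h)$ with $h\ge1$. The edges inspected for such an index start at points
\[\Pi(i-h,i'-h,l)=\Pi(i,i',l-h\kappa),\qquad l\le F(i-h,i'-h)\le S(i,i').\]
Since $h\kappa\ge1$, they all come before the first edge inspected for $(i,i')$. By (A1), the $R(i,i')$ are therefore i.i.d.\ and equal $l$ with probability $(1-q)q^l$. The recursion for $F$ is then the recursion for $G(0;\cdot)$.
\end{proof}

For $\xi\in(0,\infty)^2$, with $\gamma_1,\gamma_2$ evaluated at $\xi$, define
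\[\Lambda(V)=V_3-\gamma_1V_1-\gamma_2V_2,\qquad\lambda=\frac{\delta}{\kappa+\gamma_1+\gamma_2}.\]
The linear form $W+\lambda\Lambda$ vanishes at $k$. So there is a unique linear form $g$ on $\RR^2$ with
\begin{equation}\label{eq:g}
g\circ\Pi=W+\lambda\Lambda.
\end{equation}
It is strictly smaller than the cost on each unrestricted step:
\begin{equation}\label{eq:gap}
w(a)-g(a)=\lambda\gamma_1,\qquad w(b)-g(b)=\lambda\gamma_2,\qquad w(-d)-g(-d)=\lambda.
\end{equation}

\begin{lemma}\label{le:LLN}
The map $\xi\mapsto v=\Pi(\xi,\gamma(\xi))$ is a diffeomorphism from $(0,\infty)^2$ onto $\Cc_j$. The function $\varphi(v)=W(\xi,\gamma(\xi))$ has differential $g$ at $v$. If $z_n\in\ZZ^2$ and $z_n/n\to v$, then $H(0,z_n)/n\to\varphi(v)$ in probability.
\end{lemma}

\begin{proof}
The map is homogeneous, extends continuously to the closed quadrant, and takes values in the cone spanned by $a$ and $b$. It is injective, because $\gamma$ is increasing and so no two points of its graph differ by a non-zero multiple of $k$. It sends $(1-q,0)$ and $(0,1-q)$ to the two vectors spanning $\Cc_j$. Its image is therefore $\Cc_j$.

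The tangent plane to the graph of $\gamma$ at $\xi$ is $\ker\Lambda$. Since $\Lambda(k)\ne0$, the map $\Pi$ is injective on this plane, so we have a diffeomorphism. On the same plane $W=g\circ\Pi$, which identifies the differential of $\varphi$.

For small $\ep>0$, choose $V_n^\pm\in\ZZ^3$ with $\Pi V_n^\pm=z_n$ and $V_n^\pm/n\to(\xi,\gamma(\xi))\pm\ep k$. The limit with the plus sign lies strictly below the graph of $\gamma$, and the other lies strictly above it. By Lemma~\ref{le:LPP} and the law of large numbers for $G$, with probability tending to one we have $V_n^+\in\Rc$ and $V_n^-\notin\Rc$. This says that $W(V_n^-)<H(0,z_n)\le W(V_n^+)$. After division by $n$, the two bounds tend to $\varphi(v)\mp\ep\delta$.
\end{proof}

We can now prove Theorem~\ref{th:shape}. Let $v\in\Cc_j$. By \eqref{eq:gap}, for all small $\ep>0$ and each unrestricted step $e$,
\[\varphi(v)<\varphi(v-\ep e)+\ep w(e).\]
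Lemma~\ref{le:LLN} and translation invariance show that \eqref{eq:exit} holds for the pair $(0,\lfloor nv\rfloor)$ and $r=\lfloor\ep n\rfloor$, with probability tending to one. Then \eqref{eq:sandwich} gives $0\le f(v)-\varphi(v)\le C\ep$, and so $f=\varphi$ on $\Cc_j$.

To put this in the stated form, recall that $a+b=\kappa d$. The relation $\alpha a+\beta b=\Pi(\xi,\gamma(\xi))$ thus means that $\xi=(\alpha-\rho,\beta-\rho)$ with $\rho=\gamma(\xi)/\kappa$. This is \eqref{eq:rho}, and $W(\xi,\gamma(\xi))=\alpha w_a+\beta w_b-\delta\rho$.

Letting $\xi$ tend to $(1-q,0)$ or $(0,1-q)$, we find that $f=\|\cdot\|$ on the boundary rays of $\Cc_j$. The region between $\Cc_j$ and $\Cc_{j+1}$ lies in the cone spanned by $e_j$ and $e_{j+1}$, where $\|\cdot\|$ is linear. Convexity gives $f\le\|\cdot\|$ in this region, so equality holds there.

As $\xi_2/\xi_1\to0$, the derivative $\gamma_1$ stays bounded and $\gamma_2\to\infty$. Hence $\lambda\to0$, and \eqref{eq:gap} gives $g(a)\to w_a$ and $g(d)\to w_d$. In other words, $g$ tends to the differential of $\|\cdot\|$ on the cone spanned by $a$ and $d$. The same happens at the other boundary ray, so $f$ is continuously differentiable away from the origin.

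Finally, \eqref{eq:gap} shows that $g$ determines $\gamma_1$, and hence the direction of $\xi$. Different directions in $\Cc_j$ therefore have different differentials, and the boundary of the unit ball contains no segment inside $\Cc_j$. It contains a segment between $\Cc_j$ and $\Cc_{j+1}$ exactly when $q_j+q_{j+1}>1$. \qed

\section{Proof of Theorem \ref{th:fluct}}

Fix $v=\Pi(\xi,\gamma(\xi))\in\Cc_j$ and write $\chi=\chi(\xi)$, so that $\sigma=\lambda\chi$. Take $\theta$ from Theorem~\ref{th:DV} and set
\[\zeta=\Pi(\theta,\nabla\gamma(\xi)\cdot\theta).\]
This vector is not parallel to $v$, since $\Pi$ is injective on $\ker\Lambda$. Adding a multiple of $\xi$ to $\theta$ shifts the time coordinates in Theorem~\ref{th:DV} by $O(n^{-1/3})$ on compact sets, so that theorem remains true. It also adds the same multiple of $v$ to $\zeta$. As $v$ is not parallel to $a-b$, we may assume that $\zeta$ is a non-zero multiple of $a-b$.

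Define $H_n$ by \eqref{eq:Tn} with $H$ in place of $T$. Both $H_n$ and $T_n$ are defined for all pairs of points of $\RR^2$, and both satisfy the reverse triangle inequality of Theorem~\ref{th:DZ}(i) for all triples.

\begin{lemma}\label{le:onesource}
For every $P\in\RR^2$, each of the functions $Q\mapsto H_n(P;P+Q)$ and $Q\mapsto H_n(P-Q;P)$ converges in law to $\Lc(0;\cdot)$, uniformly on compact subsets of $\RR\times(0,\infty)$.
\end{lemma}

\begin{proof}
The law of $H$ is invariant under translations. It is also invariant under $(u,u')\mapsto(-u',-u)$, as one sees by reflecting paths through the origin and reversing them. Rounding changes $H$ by only $O(1)$. It is therefore enough to consider $H_n(0;Q)$.

Put $h(V)=\Lambda(V)/(\chi n^{1/3})$. By \eqref{eq:g},
\[H_n(0;Q)=\max\{h(V):V\in\Rc,\ \Pi V=z_n(Q)\}.\]
By Lemma~\ref{le:LPP}, replacing $\Rc$ with $\Rc^G$ does not change the law of this function of $Q$. For $V_1,V_2\ge0$, we have $V\in\Rc^G$ if and only if
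\begin{equation}\label{eq:member}
h(V)\le\frac{G(0;(V_1,V_2))-\gamma_1V_1-\gamma_2V_2}{\chi n^{1/3}}.
\end{equation}
The integer points with $\Pi V=z_n(Q)$ form a coset of $\ZZ k$. Along it, $h$ decreases in steps of order $n^{-1/3}$, and $V\in\Rc^G$ implies $V+k\in\Rc^G$.

Let $Q=(y,t)$ range over a compact subset of $\RR\times(0,\infty)$, and consider the points $V$ of this coset with $|h(V)|\le M$. The linear map $(\Pi,\Lambda)$ is invertible, so they satisfy
\[(V_1,V_2)=nt\xi+n^{2/3}y\theta+O_M(n^{1/3}).\]
By Theorem~\ref{th:DV} and the continuity of $\Lc$, the right side of \eqref{eq:member} is $\Lc(0;Q)+o(1)$ in probability, uniformly over these $Q$ and $V$. On the event that $|\Lc(0;\cdot)|<M-1$ on the compact set, the maximum is then $\Lc(0;Q)+o(1)$ uniformly in $Q$. Let $M\to\infty$.
\end{proof}

Lemma~\ref{le:LPP} describes one starting point at a time. To treat several at once we use Theorem~\ref{th:DZ}, in the way that it is applied to web distances in \cite{DZ}.

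\begin{lemma}\label{le:landscape}
The functions $H_n$ converge to $\Lc$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:onesource}, the restrictions of $H_n$ to the rational points of $\RR^4_\uparrow$ are tight in the product topology. Any subsequential limit $\Mc$ satisfies (i) and (iii) of Theorem~\ref{th:DZ}.

To check (ii), let $\tau$ be the linear form with $\tau(a)=\tau(b)=1$. Then $\tau(d)>0$, $\tau(v)>0$ and $\tau(\zeta)=0$. By \eqref{eq:cancel}, $H(u,u')$ is a minimum over two classes of paths. Those without $d$ involve no randomness, and $\tau$ increases along those without $-d$. Thus $H(u,u')$ depends only on the edges in the strip $\tau(u)\le\tau\le\tau(u')$.

Now $\tau(z_n(x,t))=nt\tau(v)+O(1)$, uniformly in $x$. Add a large fixed multiple of $d$ to each starting point, and subtract it from each ending point. This changes $H_n$ by $O(n^{-1/3})$, and makes its values over the intervals $(s_i,s_{i+1})$ depend on disjoint sets of edges. Hence (ii) holds. By Theorem~\ref{th:DZ} and Skorokhod's representation, we may couple the $H_n$ with $\Lc$ so that $H_n\to\Lc$ almost surely at all rational points.

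It remains to make the convergence uniform. Fix a compact set $K\subset\RR^4_\uparrow$, a number $\ep>0$, and a box in $\RR^2$ whose interior contains both endpoints of every element of $K$. For small rational $\eta>0$, call the points of $\eta\ZZ^2$ in this box \emph{grid points}. Write $(x,s)\prec(y,t)$ if $\eta\le t-s\le2\eta$ and $|x-y|\le\eta$.

Let $E_n$ be the event that $|H_n(P;Q)|\le\ep$ whenever $P\prec Q$ and one of $P,Q$ is a grid point. Lemma~\ref{le:onesource}, the bound \eqref{eq:Lbound} and a union bound give
\[\limsup_{n\to\infty}\PP(E_n^c)\le O(\eta^{-2})\,\PP\bigl(\eta+Z(2\eta)^{1/4}\ge\ep\bigr),\]
which tends to $0$ with $\eta$. Given $(P;Q)\in K$, choose grid points with $P^-\prec P\prec P^+$ and $Q^-\prec Q\prec Q^+$. On $E_n$, the reverse triangle inequality yields
\[H_n(P^+;Q^-)-2\ep\le H_n(P;Q)\le H_n(P^-;Q^+)+2\ep.\]
The outer terms involve finitely many rational points, so they converge to the corresponding values of $\Lc$. These are uniformly close to $\Lc(P;Q)$ when $\eta$ is small. Hence $\sup_K|H_n-\Lc|\to0$ in probability.
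\end{proof}

The last step is to bound the exit segments. As in \cite{Ran}, the bound comes from the continuity of the scaling limit. Since Lemma~\ref{le:landscape} is uniform in both endpoints, we obtain it for all pairs of endpoints simultaneously.

Fix a compact set $K\subset\RR^4_\uparrow$ and $\ep>0$, and put $r=\lceil\ep n^{1/3}\rceil$. For $(P;Q)\in K$, let $u=z_n(P)$ and $u'=z_n(Q)$. If $e$ is an unrestricted step, then $u'-re=z_n(Q')$ for some $Q'=Q+O(n^{-1/3})$. By Lemma~\ref{le:landscape} and the continuity of $\Lc$,
\[H(u,u'-re)+rw(e)-H(u,u')=r\bigl(w(e)-g(e)\bigr)+o(n^{1/3})\]
in probability, uniformly on $K$. The same estimate holds for $rw(e)+H(u+re,u')-H(u,u')$. By \eqref{eq:gap}, the main term is positive and of order $n^{1/3}$.

With probability tending to one, \eqref{eq:exit} therefore holds for all these pairs $(u,u')$. Then \eqref{eq:sandwich} gives
\[\sup_K|T_n-H_n|\le\frac{Cr}{\sigma n^{1/3}}\longrightarrow\frac{C\ep}{\sigma}.\]
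As $\ep$ is arbitrary, $T_n$ converges to $\Lc$. The Tracy--Widom limit is the case $(P;Q)=(0,0;0,1)$, because $g(v)=f(v)$. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{co:geo}]
By passing to subsequences, we may assume that $T_n\to\Lc$ uniformly on compact sets, almost surely. Let $O=(0,0)$ and $O'=(0,1)$, and let $\Gamma$ be the graph of the landscape geodesic between them. We regard $\pi_n$ as a sequence of points in the rescaled coordinates. Its steps tend to zero, and each of its points $P$ satisfies
\begin{equation}\label{eq:ongeo}
T_n(O;P)+T_n(P;O')=T_n(O;O').
\end{equation}
Suppose that $\pi_n$ leaves the $\ep$-neighbourhood of $\Gamma$ for infinitely many $n$. Since it starts on $\Gamma$, a subsequence of points $P_n\in\pi_n$ converges to some $P=(x,t)$ at distance exactly $\ep$ from $\Gamma$.

If $0<t<1$, then \eqref{eq:ongeo} gives $\Lc(O;P)+\Lc(P;O')=\Lc(O;O')$. Concatenating two geodesics produces a geodesic from $O$ to $O'$ through $P$, which contradicts uniqueness.

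If $t\le0$, then \eqref{eq:ongeo} shows that $T_n(O;P_n)$ has a finite limit $\ell$. This is impossible when $t<0$, since $T\ge0$ gives
\[T_n(O;P_n)\le\frac{g(z_n(P_n))}{\sigma n^{1/3}}\to-\infty.\]
When $t=0$ we have $x\ne0$, and the reverse triangle inequality gives $\Lc(0,-\eta;P)\ge\Lc(0,-\eta;O)+\ell$ for all $\eta>0$. By \eqref{eq:Lbound}, as $\eta\to0$ the left side tends to $-\infty$ and the right side tends to $\ell$, a contradiction. The case $t\ge1$ is symmetric.

Thus $\pi_n$ eventually lies in every neighbourhood of $\Gamma$. It also passes within $o(1)$ of every time in $[0,1]$, and $\Gamma$ is the graph of a continuous function. Hausdorff convergence follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:dense}]
After adding a small multiple of the Euclidean norm, we may assume that $N$ has a strictly convex unit ball. Start from the eight vectors of the L--X network, and repeatedly insert the sum between every two consecutive vectors. Consecutive determinants remain $1$, and $m$ remains even. Each new vector has $\kappa=1$, while $\kappa$ increases by $2$ for each old one. The largest angle between consecutive vectors tends to zero. Set $w_j=N(e_j)$. Strict convexity gives $\delta_j>0$.

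Label the vectors so that $\kappa_1=1$, that is, $e_0+e_2=e_1$. To each $z\in\ZZ^2$ attach the $m$ edges
\[\{z,z+e_0\},\qquad\{z,z+e_1\},\qquad\{z+e_0,z+e_0+e_j\}\quad(2\le j\le m-1),\]
indexed by $0,\dots,m-1$. Every edge is attached to exactly one $z$. Toss an independent fair coin at each $z$ to open either the edges of even index or those of odd index. Give a closed edge of index $j$ the weight $w_j+\delta_j$. Then (A1) holds with $q_j=1/2$, and (A3) holds because the weights are bounded.

Condition (A2) holds at the vertex $z$ for $j=0$, at $z+e_1$ with the minus sign for $j=1$, and at $z+e_0$ for $2\le j\le m-1$. For $j=m-1$ we use that the edge of index $0$ leaves $z+e_0$ in direction $e_m$, and that $m-1$ is odd. The other values of $j$ follow by changing signs.

The model is thus admissible, with $q_j+q_{j+1}=1$ for all $j$. By Theorem~\ref{th:shape}, its unit ball is strictly convex and $f\ge\|\cdot\|\ge N$. The exceptional directions are those of the vectors $e_j+e_{j+1}$, where
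\[f(e_j+e_{j+1})=N(e_j)+N(e_{j+1}).\]
As the subdivision is refined, these directions become dense, and the right side is $(1+o(1))N(e_j+e_{j+1})$ uniformly in $j$. By convexity, $f\le(1+o(1))N$ everywhere.
\end{proof}

\end{document}
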